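\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\tw}{\operatorname{tw}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The Square Fibonacci Hamiltonian]{Intervals and Cantorvals in the Spectrum of the Square Fibonacci Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spectrum of the square Fibonacci Hamiltonian, the standard separable model of a two-dimensional quasicrystal, and prove a dichotomy valid for all values of the two coupling constants. If the Hausdorff dimensions of the two one-dimensional spectra add up to at most one, the spectrum is a Cantor set of zero measure. Otherwise it is the closure of its interior. We deduce that the spectrum is a Cantorval for all but countably many couplings in an interval. This establishes the intermediate regime conjectured by Damanik, Embree, and Gorodetski.

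The main step is a version of the Palis conjecture on sums of Cantor sets for area-preserving horseshoes, in which genericity is replaced by an explicit condition on the Birkhoff coefficients of two periodic orbits. We verify this condition for the Fibonacci trace map at every coupling.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Fibonacci Hamiltonian is the operator
$$
[H_{\lambda,\omega}u](n)=u(n+1)+u(n-1)+\lambda\chi_{[1-\alpha,1)}(n\alpha+\omega \bmod 1)\,u(n)
$$
in $\ell^2(\Z)$, where $\alpha=\frac{\sqrt5-1}{2}$ and $\lambda>0$. Its spectrum $\Sigma_\lambda$ does not depend on $\omega$. Damanik, Gorodetski, and Yessen \cite{DGY} proved that $\Sigma_\lambda$ is a dynamically defined Cantor set for every $\lambda$. One of their stated aims was to prepare a theory of higher-dimensional separable models that is not confined to small or large coupling.

The basic model of this kind is the square Fibonacci Hamiltonian
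$$
H_{\lambda_1,\omega_1}\otimes I+I\otimes H_{\lambda_2,\omega_2}
$$
in $\ell^2(\Z^2)$, whose spectrum is $\Sigma_{\lambda_1}+\Sigma_{\lambda_2}$. Unlike the one-dimensional operator, it undergoes a transition: the spectrum is an interval at small coupling \cite{DG11} and a Cantor set at large coupling \cite{DEGT}. The passage from one to the other has been studied numerically \cite{DEG,EL}. In this paper we determine exactly when the spectrum contains intervals, and we describe its shape just before they disappear.

\subsection{The Spectrum of the Square Fibonacci Hamiltonian}

Write $d(\lambda)=\dim_H\Sigma_\lambda$. This function is continuous, tends to $1$ as $\lambda\to0$, and tends to $0$ as $\lambda\to\infty$; see \cite{Can,DEGT,DG11}.

\begin{theorem}\label{t.main}
Let $\lambda_1,\lambda_2>0$.

{\rm (a)} If $d(\lambda_1)+d(\lambda_2)>1$, then $\Sigma_{\lambda_1}+\Sigma_{\lambda_2}$ is the closure of its interior.

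{\rm (b)} If $d(\lambda_1)+d(\lambda_2)\le1$, then $\Sigma_{\lambda_1}+\Sigma_{\lambda_2}$ is a Cantor set of zero Lebesgue measure.
\end{theorem}

Intervals had been obtained before through Newhouse's thickness condition \cite{DG11,FTY}, which is more restrictive than the hypothesis of (a). Under that hypothesis the best result was due to Damanik and Gorodetski \cite{DG18}, building on \cite{DGS}: the spectrum has positive measure for almost every pair $(\lambda_1,\lambda_2)$. This yields no intervals, and it gives no information about a given pair or about the diagonal $\lambda_1=\lambda_2$. In (b), only the case of equality is new.

\subsection{Cantorval Spectrum}

A compact subset of $\R$ is a \emph{Cantorval} if it is the closure of its interior and has uncountably many connected components, none of them isolated. The term goes back to \cite{MO}. Damanik, Embree, and Gorodetski \cite[Problem~8.7]{DEG} conjectured that $\Sigma_\lambda+\Sigma_\lambda$ is a Cantorval at intermediate coupling; see also \cite{BGM}. To our knowledge this had not been shown for any value of $\lambda$. Let $\lambda_*$ be the smallest solution of $d(\lambda)=\frac12$.

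\begin{theorem}\label{t.cantorval}
There is $\lambda'<\lambda_*$ such that for every $\lambda\in(\lambda',\lambda_*)$, the set $\Sigma_\lambda+\Sigma_\lambda$ is the closure of its interior and has infinitely many gaps. For all but countably many $\lambda\in(\lambda',\lambda_*)$, it is a Cantorval.
\end{theorem}

For generic pairs of regular Cantor sets in a certain open set, Cantorval sums were found by Moreira, Morales, and Rivera-Letelier \cite{MMR}. We also note that the one-dimensional density of states measure has dimension less than $\frac12$ near $\lambda_*$, by \cite{DGY}. Hence, for $\lambda'$ close to $\lambda_*$, the intervals in Theorem~\ref{t.cantorval} carry a singular density of states measure; compare \cite{DG18}.

\subsection{Trace Map Dynamics and Twisted Horseshoes}

Palis conjectured that the sum of two generic regular Cantor sets either has zero measure or contains an interval, and Moreira and Yoccoz proved this in \cite{MY}. Their genericity condition is not explicit, and the lack of a verifiable criterion is the obstacle singled out in \cite{DEG,DG18}. We give such a criterion in the area-preserving setting.

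Let $f$ be a $C^\infty$ surface diffeomorphism that preserves an area form $\Omega$. A \emph{horseshoe} of $f$ is an infinite, totally disconnected, locally maximal, topologically mixing compact hyperbolic set $\Lambda$. Near a point $p\in\Lambda$ of period $n$ there are Birkhoff coordinates, in which $\Omega=du\wedge dv$ and
\begin{equation}\label{e.birkhoff}
f^n(u,v)=\big(\mu u(1+buv),\ \mu^{-1}v(1-buv)\big)+O\big((|u|+|v|)^4\big),\qquad|\mu|>1.
\end{equation}
Put $\tw(p)=b/\log|\mu|$. We call $\Lambda$ \emph{twisted} if $\tw$ is not constant on the periodic points of $\Lambda$.

\begin{theorem}\label{t.horseshoe}
For $i=1,2$, let $\Lambda_i$ be a twisted horseshoe, and let $\gamma_i$ be a smooth regular curve, parametrized by $\R$ and transversal to $W^s(\Lambda_i)$, such that $\mathcal K_i=\gamma_i^{-1}(W^s(\Lambda_i))$ is compact and nonempty. If $\dim_H\mathcal K_1+\dim_H\mathcal K_2>1$, then $\mathcal K_1+\mathcal K_2$ is the closure of its interior.
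\end{theorem}

The two horseshoes may coincide. The closest result without a genericity assumption that we know of is due to Algom, Rodriguez Hertz, and Wang \cite{ARW}. They prove absolute continuity of convolutions in which one factor is self-conformal for a nonlinear $C^2$ iterated function system. Absolute continuity does not by itself give intervals, and the Cantor sets produced by horseshoes are in general only of class $C^{1+\gamma}$.

To apply Theorem~\ref{t.horseshoe}, consider the trace map $T(x,y,z)=(2xy-z,x,y)$ on its invariant surface
$$
S_\lambda=\big\{x^2+y^2+z^2-2xyz=1+\tfrac{\lambda^2}{4}\big\}.
$$
Since $\det DT=-1$, the map $T$ reverses the Leray area form of $S_\lambda$, and $T^2$ preserves it. The set $\Lambda_\lambda$ of points with bounded orbits is a horseshoe \cite{Can,Cas,DG09}. By \cite{Su}, $\Sigma_\lambda$ is the set of $E$ for which $(\frac{E-\lambda}{2},\frac E2,1)\in W^s(\Lambda_\lambda)$. By \cite{DGY}, this line is transversal to $W^s(\Lambda_\lambda)$ for every $\lambda>0$. Theorem~\ref{t.main}(a) therefore follows from Theorem~\ref{t.horseshoe} and the next result.

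\begin{theorem}\label{t.twist}
For every $\lambda>0$, $\Lambda_\lambda$ is a twisted horseshoe of $T^2$.
\end{theorem}

The coefficient $b$ is, up to a factor, the value of the Anosov cocycle \cite{HK}. Leclerc \cite{Lec} brought this cocycle, and its relation to the temporal distance function, into the study of the trace map. He used it to prove Fourier decay of the density of states measure at small coupling. We work with the same orbit of period two, by a different computation.

\subsection{Outline of the Proof}

Small pieces of $\mathcal K_i$ are close to affine copies of certain limit sets, as in \cite{MY}. On a product of two limit sets we construct a measure whose slices by the lines $x+y=t$ all obey the bounds expected of a typical slice (Section~\ref{s.words}). We then show that its image under addition has a continuous density (Section~\ref{s.density}). The positivity set of this density provides a recurrent compact set in the sense of \cite{MY}, and hence intervals (Section~\ref{s.intervals}).

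Continuity is proved by counting. If a high-frequency part of the density is large at one configuration, it is large at many renormalizations of that configuration. On the other hand, the twist forces configurations with different pasts to acquire different phases along a slice. So only a few preimages of a given configuration can carry a large value. The number of large values therefore decreases from one scale to the next, until none are left.

The use of a projection theorem at every scale follows \cite{HS,MY}. Turning a difference in the past into a drift in the future is in the spirit of \cite{BQ}. Lemma~\ref{l.flat} is an elementary variant of the flattening results of \cite{Kh,RS}.

\section{Limit Geometries}\label{s.geom}

Let $\Lambda$ be a twisted horseshoe of $f$. Passing to an iterate, we assume that $\tw$ takes different values at two fixed points. Choose a Riemannian metric that is Euclidean in Birkhoff coordinates near these points. The stable and unstable laminations extend to invariant foliations of a neighborhood of $\Lambda$, with tangent fields $E^s,E^u$ of class $C^{1+\gamma}$ for some $\gamma\in(0,1)$. Fix a Markov partition into small disjoint rectangles bounded by leaves, with corners in $\Lambda$. For both facts see \cite[Appendices~1 and~2]{PT}. Put $\tau=\log\|Df|_{E^u}\|$.

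A point of $\Lambda$ is coded as $\theta.\xi$, with \emph{past} $\theta=(\dots,\theta_{-1},\theta_0)$ and \emph{future} $\xi=(\xi_1,\xi_2,\dots)$. All words and concatenations below are admissible. The points with past $\theta$ lie on an unstable segment $W_\theta$ that crosses the rectangle $\theta_0$. If $\theta_0=\theta_0'$, let $\dist(\theta,\theta')$ be the distance from $W_\theta$ to $W_{\theta'}$ along a fixed stable side of the rectangle. Otherwise let it be $1$.

Let $x_\theta:W_\theta\to[0,1]$ be the diffeomorphism whose arclength derivative $\varrho_\theta>0$ satisfies
\begin{equation}\label{e.affine}
\log\varrho_\theta(q')-\log\varrho_\theta(q)=\sum_{j\le-1}\big(\tau(f^jq)-\tau(f^jq')\big),
\end{equation}
with an orientation that depends only on $\theta_0$. We write $x_\theta(\xi)=x_\theta(\theta.\xi)$ and $K_\theta=x_\theta(W_\theta\cap\Lambda)$. The map $f$ is affine in these coordinates. So for every finite word $a$,
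$$
x_\theta(a\xi)=c(\theta,a)+r(\theta,a)\,x_{\theta a}(\xi),
$$
and the cocycle $-\log|r|$ is cohomologous to $\tau$. If $a$ is the longest common prefix of $\xi$ and $\xi'$, then $|x_\theta(\xi)-x_\theta(\xi')|\asymp|r(\theta,a)|$. Since $f$ preserves area,
\begin{equation}\label{e.contract}
\dist(\theta a,\theta'a)\asymp|r(\theta,a)|\dist(\theta,\theta').
\end{equation}

If $\theta_0=\theta'_0$, let $\pi_{\theta\theta'}:[0,1]\to[0,1]$ be the stable holonomy from $W_\theta$ to $W_{\theta'}$ in these coordinates, and put
$$
L_{\theta\theta'}(\xi)=\log\pi'_{\theta\theta'}(x_\theta(\xi)).
$$
For a H\"older function $A$ on $\Lambda$, let $A(\xi,m)$ be the Birkhoff sum of $A$ at $\theta.\xi$ up to the first $n$ with $|r(\theta,\xi_1\dots\xi_n)|\le e^{-m}$. It depends on $\theta$ only through a bounded error, which will never matter. Finally, put $\langle u\rangle=u\log(e/u)$.

\begin{lemma}\label{l.geom}
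There is a H\"older function $A$ on $\Lambda$ with the following properties. Let $\theta_0=\theta'_0$, $\Delta=\dist(\theta,\theta')$, and $u=x_\theta(\xi')-x_\theta(\xi)$.

{\rm (a)} $|\log\pi'_{\theta\theta'}|\le C\langle\Delta\rangle$ on $[0,1]$.

{\rm (b)} $x_{\theta'}(\xi')-x_{\theta'}(\xi)=u\exp\big(L_{\theta\theta'}(\xi)+O(\langle\Delta|u|\rangle)\big)$.

{\rm (c)} There are $\sigma$ and $B$, depending only on $\theta,\theta'$, with $|\sigma|\asymp\Delta$ and $|\sigma B|\le C\langle\Delta\rangle$, such that for $|u|\ge\Delta$,
$$
L_{\theta\theta'}(\xi')-L_{\theta\theta'}(\xi)=\sigma u\big(B+A(\xi,\log\tfrac1{|u|})+O(1)\big).
$$
\end{lemma}

\begin{proof}
We first define $A$. On the segments $W_\theta$, the derivative of $\tau$ along the leaf is a smooth function of the point, of $E^u$, and of the curvature $\varkappa$ of the leaf. The curvature obeys $\varkappa\circ f=a_1\varkappa+a_0$, where $a_0,a_1$ are smooth functions of the point and of $E^u$, and $|a_1|=|\mathrm{Jac}f|e^{-3\tau}$. Solve this equation by iterating backwards, with a cutoff that equals $1$ on the rectangles. Along an orbit segment of length $n$ with expansion $M$, the product of the $a_1$ is $O(M^{-3})$, while $\|Df^{-n}\|=O(M)$. So the $n$th term of the series has local $C^{1+\gamma}$ norm $O(n^2M^{\gamma-2})$, and $\varkappa$ extends to a $C^{1+\gamma}$ function. Hence there is a $C^{1+\gamma}$ one-form $\beta$ on the rectangles that vanishes on $E^s$ and equals $d\tau$ along each $W_\theta$. Define $A$ by $d\beta=A\,\Omega$.

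Take $q,q'\in W_\theta$ with holonomy images $\bar q,\bar q'\in W_{\theta'}$, and let $Q$ be the oriented quadrilateral $q\,q'\bar q'\bar q$. Put
$$
\partial_j=\tau(f^jq')-\tau(f^jq)-\tau(f^j\bar q')+\tau(f^j\bar q).
$$
If $f^jQ$ lies in a rectangle, Stokes' theorem gives, with signed area,
\begin{equation}\label{e.stokes}
\partial_j=\int_{f^jQ}A\,\Omega=\mathrm{area}(Q)\big(A(f^jq)+O((\operatorname{diam}f^jQ)^\gamma)\big).
\end{equation}
Let $n$ be maximal such that $\theta,\theta'$ agree in the positions $-n,\dots,0$. Then $n=O(\log(e/\Delta))$, and \eqref{e.stokes} holds for $-n\le j\le0$. The unstable sides of $f^{-n}Q$ have length $O(|\mathrm{area}(Q)|)$, so $\sum_{j<-n}|\partial_j|=O(|\mathrm{area}(Q)|)$.

(a) The arclength derivative of the holonomy is $1+O(\Delta)$. By \eqref{e.affine}, the increment of $\log\pi'_{\theta\theta'}$ from $q$ to $q'$ is therefore $\sum_{j\le-1}\partial_j+O(\Delta)=O(\langle\Delta\rangle)$. Since $\pi_{\theta\theta'}$ fixes $0$ and $1$, (a) follows.

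(b) Let $a$ be the longest common prefix of $\xi$ and $\xi'$. On the interval belonging to $a$, the map $\pi_{\theta\theta'}$ differs from $\pi_{\theta a,\theta'a}$ by affine changes of variable. Apply (a) to the latter and use \eqref{e.contract}.

(c) Let $q=\theta.\xi$ and $q'=\theta.\xi'$, and let $n'$ be the length of $a$. The logarithm of the arclength derivative of the holonomy at $q$ is $\sum_{j\ge0}(\tau(f^jq)-\tau(f^j\bar q))$. Thus
\begin{equation}\label{e.temporal}
L_{\theta\theta'}(\xi')-L_{\theta\theta'}(\xi)=\sum_{j\in\Z}\partial_j=\mathrm{area}(Q)\Big(\sum_{j=-n}^{n'}A(f^jq)+O(1)\Big).
\end{equation}
Indeed, \eqref{e.stokes} holds for $-n\le j\le n'$ with summable errors, and the tail $j>n'$ is bounded like the tail $j<-n$. Up to $O(1)$, the part of the Birkhoff sum with $j<0$ is a number $B$ independent of $\xi$.

The strip between $W_\theta$ and $W_{\theta'}$ is mapped by $f^{-n}$ to a box of height $\asymp1$ and width $\asymp\Delta$. The stable foliation is $C^{1+\gamma}$. So the area of a stable substrip of this box is proportional to the affine length of its base, up to a factor $1+O(\Delta^\gamma)$. That is, $\mathrm{area}(Q)=\sigma u(1+O(\Delta^\gamma))$ with $|\sigma|\asymp\Delta$. Since $(n+n')\Delta^\gamma=O(1)$ for $|u|\ge\Delta$, we obtain (c).
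\end{proof}

\begin{lemma}\label{l.cohom}
For no $c\in\R$ is $A-c\tau$ a coboundary. Moreover, $\tau$ is not cohomologous to a function with values in a discrete subgroup of $\R$.
\end{lemma}

\begin{proof}
Use the coordinates \eqref{e.birkhoff} at one of the two fixed points $p$. The slope of $E^u$ is $c'v+o(|u|+|v|)$, and therefore
$$
\tau=\log|\mu|+2buv+c''v^2+o(u^2+v^2).
$$
Apply \eqref{e.stokes} to small quadrilaterals with comparable sides, corners in $\Lambda$, and one corner at $p$. We get $A(p)=-2b$. Hence $A(p)/\tau(p)=-2\tw(p)$, which proves the first claim.

If the second claim failed, all the sums \eqref{e.temporal} would lie in a discrete group. But $A(p)\ne0$ at one of the two fixed points, and near it these sums take arbitrarily small nonzero values.
\end{proof}

\section{The Twist of the Trace Map}

\begin{proof}[Proof of Theorem~\ref{t.twist}]
After the coordinates are doubled, orbits in $S_\lambda$ become sequences with
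\begin{equation}\label{e.trace}
t_{k+1}+t_{k-2}=t_kt_{k-1},\qquad t_k^2+t_{k-1}^2-t_{k+1}t_{k-2}=4+\lambda^2.
\end{equation}
The first equation, used twice, gives
\begin{equation}\label{e.trace2}
t_{k+2}-t_{k-2}=(1+t_k)(t_{k+1}-t_{k-1}).
\end{equation}
Let $\sigma_0>4$ solve $\sigma_0^2-3\sigma_0=4+\lambda^2$, and put $y=2\sigma_0+1=4+\sqrt{25+4\lambda^2}$. The two positive numbers whose sum and product both equal $\sigma_0$ form a solution of \eqref{e.trace} of period two. Let $P$ be a point of this orbit. We claim that $b\ne0$ at $P$.

In formal Birkhoff coordinates, $T^2(u,v)=(\zeta^2u,\zeta^{-2}v)$ with $\zeta^2=\mu(1+buv+\cdots)$. Along the orbit of $(\varepsilon w,\varepsilon/w)$ we therefore have
$$
1+t_k=\sum_{n\in\Z}p_n(w\zeta^k)^n\quad(k\text{ odd}),\qquad 1+t_k=\sum_{n\in\Z}q_n(w\zeta^k)^n\quad(k\text{ even}),
$$
where $p_n$ and $q_n$ are $\varepsilon^{|n|}$ times power series in $\varepsilon^2$. At $\varepsilon=0$ we have $p_0q_0=y$ and $p_0+q_0=\frac{y+3}2$. Put $c=\zeta+\zeta^{-1}$ and $[n]=(\zeta^n-\zeta^{-n})/(\zeta-\zeta^{-1})$. Then \eqref{e.trace2} reads
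$$
[2n]\,p_n=\sum_j[j]\,q_jp_{n-j},\qquad[2n]\,q_n=\sum_j[j]\,p_jq_{n-j}.
$$
For $n=\pm1$ and to leading order, this says $cp_{\pm1}=p_0q_{\pm1}$ and $cq_{\pm1}=q_0p_{\pm1}$. So $c^2=y$ at $\varepsilon=0$, and we take $c>0$. Rescaling $u$ and $v$ does not affect whether $b$ vanishes. We may thus assume that $p_{\pm1}=\varepsilon\sqrt{p_0}$ and $q_{\pm1}=\varepsilon\sqrt{q_0}$ to leading order.

We now compute modulo $\varepsilon^4$. The equations for $n=2$ are
$$
(y-2)p_2-p_0q_2=\varepsilon^2,\qquad(y-2)q_2-q_0p_2=\varepsilon^2,
$$
whence $p_2+q_2=\frac{5\varepsilon^2}{2(y-4)}$. Those for $n=1$ are $cp_1(1-q_2)=q_1(p_0-p_2)$ and $cq_1(1-p_2)=p_1(q_0-q_2)$, up to $O(\varepsilon^5)$. Multiplying them, we find
\begin{equation}\label{e.c2}
c^2=p_0q_0+y(p_2+q_2)-q_0p_2-p_0q_2=p_0q_0+\frac{2y-3}{y-4}\,\varepsilon^2.
\end{equation}
Let $\sigma=p_0+q_0-2$. The coefficients of $w^0$ in the two equations \eqref{e.trace} give
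$$
p_0q_0=2\sigma+1-y\varepsilon^2,\qquad\sigma^2-3\sigma-(y^2-7y-3)\varepsilon^2=4+\lambda^2.
$$
Thus $\sigma=\sigma_0+\frac{y^2-7y-3}{y-4}\varepsilon^2$, and \eqref{e.c2} becomes
$$
c^2=y+\frac{(y-9)(y+1)}{y-4}\,\varepsilon^2=y+\frac{4\lambda^2}{\sqrt{25+4\lambda^2}}\,\varepsilon^2.
$$
This proves $b\neq0$.

Since $T$ reverses the area form, $(u\circ T^{-1},-v\circ T^{-1})$ are Birkhoff coordinates at $T(P)$. Therefore $\tw(T(P))=-\tw(P)\ne0$.
\end{proof}

\section{Regular Words}\label{s.words}

We now consider two twisted horseshoes. Let $d_1,d_2\in(0,1)$ be the dimensions of their sets $K_\theta$, let $A_1,A_2$ be the functions from Lemma~\ref{l.geom}, and put $\delta=d_1+d_2-1$. Let $r_0>0$ be a lower bound for $|r(\theta,a)|$ over single letters $a$.

The space $Z$ of \emph{states} consists of all $z=(\theta^1,\theta^2,s,v)$, where $\theta^i$ is a past for $\Lambda_i$ and $|v|,|sv|\in[r_0/2,2]$. Let $Z^\circ$ be the subset where $|v|,|sv|\in[3r_0/4,3/2]$. The variable $v$ serves only to keep track of scales. For a pair of futures $\xi=(\xi^1,\xi^2)$, put
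$$
x^z(\xi)=x_{\theta^1}(\xi^1),\qquad X^z(\xi)=x_{\theta^1}(\xi^1)+s\,x_{\theta^2}(\xi^2).
$$
For a pair of words $w=(a^1,a^2)$ and a scale $h$, put $r_w=r(\theta^1,a^1)$ and
$$
zw=\big(\theta^1a^1,\ \theta^2a^2,\ s\,r(\theta^2,a^2)/r_w,\ v\,r_w/h\big).
$$
Then
\begin{equation}\label{e.renorm}
x^z(w\xi)=x_w+r_w\,x^{zw}(\xi),\qquad X^z(w\xi)=X_w+r_wX^{zw}(\xi),
\end{equation}
where $(x_w,X_w)$ is the value of $(x^z,X^z)$ at a point of the cylinder $[w]$ that depends only on $w$. The numbers $r_w,x_w,X_w$ depend on $z$.

Let $\dist(z,z')$ be the maximum of $|s-s'|$ and the two distances between pasts. It ignores $v$. If $\dist(z,z')$ is small and $zw\in Z$, Lemma~\ref{l.geom}(a) gives
\begin{equation}\label{e.lip}
|x^z-x^{z'}|+|X^z-X^{z'}|+\Big|\frac{r_w(z')}{r_w(z)}-1\Big|+\dist(zw,z'w)\le C\langle\dist(z,z')\rangle.
\end{equation}

For $h<r_0/2$, let $\mathcal S_h(z)$ be the set of $w=(a^1,a^2)$ in which $a^1$ is a minimal word with $|v\,r(\theta^1,a^1)|\le h$, and $a^2$ is a minimal word with $|sv\,r(\theta^2,a^2)|\le h$. The cylinders $[w]$ partition the pairs of futures. For suitable constants $C_0,c_0>0$, the functions $x^z,X^z$ oscillate by at most $C_0h$ on each of them, and the points $(x_w,X_w)$ are $c_0h$-separated.

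Let $\mu_z$ be the law of $\xi$ under the product of the equilibrium states of $-d_i\tau_i$, conditioned on $\theta_0^1$ and $\theta_0^2$. Then $\mu_z[w]\asymp h^{1+\delta}$ for $w\in\mathcal S_h(z)$.

\begin{lemma}\label{l.renewal}
There is a finite measure $\mathfrak m=\mathfrak m_1\times\mathfrak m_2\times ds\,dv$ on $Z$ such that for every continuous $G\ge0$,
$$
\limsup_{h\to0}\ \sup_{z\in Z}\ h^{1+\delta}\sum_{w\in\mathcal S_h(z)}G(zw)\le\int G\,d\mathfrak m.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{l.cohom}, Lalley's renewal theorem \cite[Theorem~1]{La} applies to each horseshoe. It provides a measure $\mathfrak m_i$ on pasts and a continuous function $e_i$ such that, for every H\"older function $g\ge0$,
$$
h^{d_i}\sum_{a:\,|r(\theta,a)|\ge h}g(\theta a)\longrightarrow e_i(\theta)\int g\,d\mathfrak m_i\quad\text{uniformly in }\theta.
$$
Take differences of this relation. It follows that $h^{d_i}$ times the counting measure on the points $(\theta a,|r(\theta,a)|/h)$ converges, uniformly in $\theta$, to the product of $\mathfrak m_i$ and a locally bounded density on $(0,\infty)$. Multiply the two limits, sum over the possible signs of $s$ and $v$, and absorb the constants into $\mathfrak m_1$.
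\end{proof}

\begin{lemma}\label{l.flat}
Let $\rho,c\in(0,1)$, $\kappa\in(0,\frac15)$, and $C_0\ge1$. For every sufficiently large $k$ there is $C$ with the following property.

Let $\mathcal A_0,\dots,\mathcal A_n$ be increasingly fine partitions of a finite probability space, and let $Y$ oscillate by at most $C_0\rho^j$ on each atom of $\mathcal A_j$. For $j<n$, call an atom of $\mathcal A_j$ concentrated if some interval of length $\rho^{j+1}$ carries more than $1-\rho$ of the conditional law of $Y$. Suppose that the probability of lying in a concentrated atom for more than $\kappa n$ values of $j$ is at most $\rho^{cn}$. Then independent copies of $Y$ satisfy
$$
\PP\big(|Y_1+\dots+Y_k-Y_{k+1}-\dots-Y_{2k}|\le\rho^n\big)\le C\rho^{(1-5\kappa)n}.
$$
\end{lemma}

\begin{proof}
Let $S$ be the signed sum, and let $\EE_j$ denote conditional expectation given the $2k$ atoms of level $j$. Put $S_j=\EE_jS$ and $U_j=\exp(-|S_j|/(\sqrt k\rho^j))$. Call $j$ \emph{active} if at least $k$ of these atoms are not concentrated. Let $J$ be large and $k\ge\rho^{-2J}$. The constants $C'$ below do not depend on $J$ or $k$.

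Conditionally, $V=(S_{j+J}-S_j)/(\sqrt k\rho^j)$ is a sum of $2k$ independent centered variables bounded by $C_0/\sqrt k$. So $\EE_je^{|V|/\kappa}\le C'$. With $u=S_j/(\sqrt k\rho^j)$, we have
$$
U_{j+J}=e^{-|u+V|/\rho^J}\le U_j\,e^{|V|}\,e^{-|u+V|/(2\rho^J)}.
$$
If $j$ is active, $V$ has variance at least $\rho^3/4-C_0^2\rho^{2J}\ge\rho^3/8$. The Berry--Esseen theorem then shows that $V$ lies in any given interval of length $\rho^J$ with probability at most $C'\rho^J$. By H\"older's inequality,
$$
\EE_jU_{j+J}\le C'U_j\ \text{ always},\qquad\EE_jU_{j+J}\le C'\rho^{(1-\kappa)J}U_j\ \text{ if $j$ is active}.
$$
Fix $J$ with $C'\le\rho^{-\kappa J}$. Iterating along one residue class modulo $J$ gives
$$
\EE\big[U_{j_*}\,\rho^{-(1-\kappa)Ja}\big]\le\rho^{-\kappa n}.
$$
Here $j_*$ is the element of the class in $(n-J,n]$, and $a$ is the number of active $j<j_*$ in the class.

Outside an event of probability $4^k\rho^{c\kappa kn}\le4^k\rho^n$, at most $\kappa k$ of the copies meet more than $\kappa n$ concentrated atoms. In that case at most $3\kappa n$ indices are inactive, so some class has $Ja\ge(1-3\kappa)n-J$. If also $|S|\le\rho^n$, then $U_{j_*}$ is bounded below in terms of $k$ and $C_0$. Markov's inequality completes the proof, since $(1-\kappa)(1-3\kappa)-\kappa\ge1-5\kappa$.
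\end{proof}

From here until the end of the proof of Theorem~\ref{t.horseshoe}, we assume $\delta>0$.

\begin{prop}\label{p.words}
For every $\kappa\in(0,1)$ there is $k$ with the following property. Let $\epsilon>0$ and $h=e^{-m}$, where $m$ is a sufficiently large integer. Then for every $z\in Z$ there is $W_z\subset\mathcal S_h(z)$ such that, with $W_z(t)=\{w\in W_z:|X_w-t|\le h\}$:
\begin{itemize}
\item[(W1)] $\#W_z\ge c\,h^{-1-\delta}$, where $c>0$ depends only on the horseshoes.
\item[(W2)] $\#W_z(t)\le h^{-\delta-\epsilon}$ for every $t$.
\item[(W3)] For every $t$, at most $h^{1-\kappa-2k\delta}$ tuples in $W_z(t)^{2k}$ satisfy
$$
|x_{w_1}+\dots+x_{w_k}-x_{w_{k+1}}-\dots-x_{w_{2k}}|\le h.
$$
\item[(W4)] If $w\in W_z$, $\xi\in[w]$, $\alpha_0\in\R$, and $\max(|\alpha_1|,|\alpha_2|)=1$, then at most $\epsilon m$ integers $j\in[0,m]$ satisfy
$$
|\alpha_0+\alpha_1A_1(\xi^1,j)+\alpha_2A_2(\xi^2,j)|\le m^{1/4}.
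$$
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: most words satisfy} (W4). Choose $c_i$ so that $A_i-c_i\tau_i$ has mean zero for the equilibrium state. By Lemma~\ref{l.cohom} and the invariance principle \cite{DP}, the processes
$$
m^{-1/2}\big(A_i(\xi^i,um)-c_ium\big),\qquad u\in[0,1],\quad i=1,2,
$$
converge in law to independent nondegenerate Brownian motions $B_1,B_2$. The points of the curve $(u,B_1(u),B_2(u))$ at four distinct times are almost surely not coplanar. By Fubini's theorem, the curve almost surely spends zero time in every affine plane of $\R^3$. By compactness, the largest time it spends in the $\varepsilon$-neighborhood of a plane tends to zero with $\varepsilon$. A failure of (W4) keeps the rescaled curve within $O(m^{-1/4})$ of a plane for time at least $\epsilon/2$. So the $\mu_z$-measure of the words that violate (W4) tends to zero, uniformly in $z$.

\emph{Step 2: multiplicities.} Let $\rho<r_0/2$ and $n=\lfloor\log h/\log\rho\rfloor$. Each $w\in\mathcal S_h(z)$ has ancestors $w^{(j)}\in\mathcal S_{\rho^j}(z)$ for $1\le j\le n$. Let $w^{(0)}$ be the empty word. Define $M_j(w)$ as $\rho^\delta$ times the number of children $w'$ of $w^{(j)}$ with
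$$
|X_{w'}-X_{w^{(j+1)}}|\le(2C_0+2)\rho^{j+1}.
$$
The constants $C,C_2,C_3$ in this proof do not depend on $\rho$. The $\mu_z$-expectation of $M_j$ given $w^{(j)}$ is at most $CG_\rho(zw^{(j)})$, where
$$
G_\rho(z)=\frac1\rho\iint\Big(2-\frac{|X^z(\xi)-X^z(\xi')|}{C\rho}\Big)_+d\mu_z(\xi)\,d\mu_z(\xi').
$$
The set of $s$ in a bounded range with $|u_1+su_2|\le C\rho$ has measure $O(\rho/(|u_1|+|u_2|))$. Since $d_1+d_2>1$, the image of $\mu_z$ on $K_{\theta^1}\times K_{\theta^2}$ has bounded $1$-energy. Hence $\int G_\rho\,d\mathfrak m\le C$.

By Lemma~\ref{l.renewal}, the expectation of $\sum_{j<n}M_j$ is at most $Cn$ once $n$ is large. So there is $C_2$ such that the words with
$$
\prod_{j<n}(1+M_j(w))\le C_2^n
$$
have measure at least $\frac34$. We call these words \emph{$\rho$-regular}.

Every finite tree has a leaf such that the number of leaves is at most the product of the numbers of children along the path to that leaf. Consider the tree of ancestors of a set of $\rho$-regular words with $|X_w-t|\le h$. In this tree $w^{(j)}$ has at most $\rho^{-\delta}M_j(w)$ children. So the set has
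\begin{equation}\label{e.tree}
O_\rho\big(C_2^n\,h^{-\delta}\big)
\end{equation}
elements.

\emph{Step 3: choice of $W_z$.} Put $\kappa'=\kappa/10$. We choose $\rho$ small depending on $\kappa'$, and then $k$ large. We may assume $\epsilon\le\kappa/(8k)$. Choose $\rho'$ with $C_2<\rho'^{-\epsilon}$. Let $W_z$ consist of the words that are $\rho$-regular, are $\rho'$-regular, and satisfy (W4). They have measure at least $\frac14$, which gives (W1). The bound \eqref{e.tree} for $\rho'$ gives (W2).

\emph{Step 4: proof of} (W3). We may assume $\#W_z(t)\ge h^{-\delta+1/(2k)}$, since otherwise there is nothing to prove. Give $W_z(t)$ the uniform measure, put $Y=x_w$, and let $\mathcal A_j$ be generated by $w^{(j)}$. In each concentrated atom fix an interval as in Lemma~\ref{l.flat}, and call a child \emph{heavy} if $Y$ takes a value in this interval on it. By separation there are at most $C_3$ heavy children.

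Fix a set of $\lceil\kappa'n/2\rceil$ levels. The probability of passing from a concentrated atom to a child that is not heavy at all these levels is at most $\rho^{\kappa'n/2}$. By the argument for \eqref{e.tree}, the probability of passing to a heavy child at all of them is
$$
O_\rho\big((C_2C_3)^n\rho^{\delta\kappa'n/2}h^{-1/(2k)}\big).
$$
There are at most $2^n$ sets of levels. So for $\rho$ small and $k,n$ large, the hypothesis of Lemma~\ref{l.flat} holds with $\kappa'$ and $c=\delta\kappa'/5$. By that lemma and (W2), the number of tuples in (W3) is $O_{\rho,k}(h^{-2k\delta-\kappa/4}h^{1-\kappa/2})$. This suffices for small $h$.
\end{proof}

We turn these sets into a Markov chain on $Z$. Take a finite Lipschitz partition of unity $(\phi_i)$ on $Z$ with at most four nonzero terms at each point, and take $z_i\in\operatorname{supp}\phi_i$. Make the supports so small that for $z\in\operatorname{supp}\phi_i$ and $w\in W_{z_i}$ we have $zw\in Z^\circ$, and $x_w,X_w$ differ by at most $h$ from their values at $z_i$. Put
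$$
p(w|z)=\sum_i\phi_i(z)\,\frac{\mathbf 1_{W_{z_i}}(w)}{\#W_{z_i}}.
$$
This is Lipschitz in $z$, with a constant depending on $h$, and it is $O(h^{1+\delta})$.

A \emph{path} from $z$ is a finite or infinite sequence of steps $w_1w_2\dots$ with $p(w_i|zw_1\dots w_{i-1})>0$ for all $i$. For a path $w$ of $n$ steps, let $p(w|z)$ be the product of these numbers. We use \eqref{e.renorm} for $w$ at scale $h^n$, so that $|r_w|\asymp h^n$. Let $\PP_z$ be the law of the infinite path. We regard an infinite path as a pair of futures $\xi$.

\section{Continuity of the Density}\label{s.density}

We fix the constants in the following order. Let
$$
\beta=1/\lceil120/\delta\rceil,\qquad\kappa=\beta\delta/96,
$$
and take $k$ from Proposition~\ref{p.words}. Put $\eta=\kappa/(2k)$ and $q=500/\eta$, and choose an integer $J$ with
\begin{equation}\label{e.J}
\delta(J-100)/3>12q+500.
\end{equation}
Next $\epsilon$ is chosen sufficiently small, and finally $h$.

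\begin{prop}\label{p.density}
The law of $X^z$ under $\PP_z$ has a density $g(z,\cdot)$, and $g$ is continuous on $Z\times\R$.
\end{prop}

Throughout the proof, $N$ is a large integer and
$$
H=h^N,\qquad\ell_j=H^{j+10}.
$$
We write $a\lessapprox b$, or $a=O^*(b)$, if $|a|\le H^{-C\epsilon}b$ for all large $N$, with $C$ independent of $\epsilon$, $h$, and $N$. Constants depending on $h$ and powers of $N$ are $O^*(1)$. So is $C^N$ if $C$ does not depend on $h$, because $h$ is chosen after $\epsilon$. Constants in $O(\cdot)$ and $\asymp$ do not depend on $h$ unless this is indicated.

\subsection{Slices}

Fix $z_0\in Z$ and $t_0\in\R$, and write $x=x^{z_0}$. Let $\Gamma$ be the set of infinite paths from $z_0$ with $|X^{z_0}-t_0|\le C_1H^{20}$, where $C_1$ is a large constant. Put
$$
\nu=H^{-20}\,\PP_{z_0}|_\Gamma.
$$
For an interval $I$, let $\nu_I$ be the restriction to $I$ of the image of $\nu$ under $x$. All estimates are uniform in $z_0$ and $t_0$.

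\begin{lemma}\label{l.slice}
{\rm (a)} Let $n\le(J+30)N$. Every path of $n$ steps has probability $O^*(h^{(1+\delta)n})$. For any $z$ and $t$, there are $O^*(h^{-\delta n})$ such paths from $z$ with $X_w=t+O(h^n)$.

{\rm (b)} Let $H^{20}\le r'\le r=|I|\le1$. Then $\nu_I(I)\lessapprox r^\delta$, and $x(\Gamma)\cap I$ is covered by $O^*((r/r')^\delta)$ intervals of length $r'$.

{\rm (c)} Under the same assumptions,
$$
\nu_I^{\otimes2k}\{|x_1+\dots+x_k-x_{k+1}-\dots-x_{2k}|\le r'\}\lessapprox r^{2k\delta}(r'/r)^{1-\kappa}.
$$
\end{lemma}

\begin{proof}
Suppose that $X$ is prescribed up to $O(h^i)$ and that the first $i-1$ steps are given. By \eqref{e.renorm}, the $i$th step lies in one of $O(1)$ sets $W_{z'}(t')$. This leaves $O(h^{-\delta-\epsilon})$ choices. If $x$ is also prescribed up to $O(h^i)$, there are $O(1)$ choices. Each choice has probability $O(h^{1+\delta})$. This proves (a) and (b).

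For (c), reveal the steps of the $2k$ paths simultaneously, and consider a step $i$ with $r\ge h^i\ge r'$. Given the earlier steps, the new steps $w_1,\dots,w_{2k}$ must place $\sum_lu_lx_{w_l}$ in a given interval of length $O(h)$, where the $u_l$ are given and $|u_l|\asymp1$. Let $\varsigma_l$ be the counting measure on the numbers $x_w$ for one of the sets $W_{z'}(t')$ available to $w_l$. By Esseen's inequality and H\"older's inequality, the number of tuples is at most
$$
Ch\int_{|\zeta|\le c/h}\prod_l|\hat\varsigma_l(u_l\zeta)|\,d\zeta\le C'\max_l\,h\int_{|\zeta|\le1/h}|\hat\varsigma_l(\zeta)|^{2k}\,d\zeta.
$$
By positivity of the Fej\'er kernel and (W3), this is $O(h^{1-\kappa-2k\delta})$. So the step has probability $O(h^{2k+1-\kappa})$. Earlier steps have probability $O(h^{2k(1+\delta)})$, and later ones up to step $20N$ have probability $O(h^{2k(1-\epsilon)})$. Multiplying these bounds gives (c).
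\end{proof}

For nearby states $z,z'$, put
$$
D_{zz'}(\xi)=L_{\theta^1\theta'^1}(\xi^1)-L_{\theta^2\theta'^2}(\xi^2)-\log(s'/s).
$$
To first order, this is the derivative of $X^{z'}-X^z$ along a slice. By the chain rule, $D_{zz'}=D_{z_0z'}-D_{z_0z}$. The next lemma is where (W4), and with it the twist, is needed.

\begin{lemma}\label{l.nondeg}
Let $z,z'$ lie within distance $H^{20}$ of $z_0$, with $\Delta=\dist(z,z')\ge\ell_J$, and let $H\le r\le H^{\delta/40}$. Then the image under $x$ of
$$
\{\xi\in\Gamma:|D_{zz'}(\xi)|\le r\Delta\}
$$
is covered by $O^*(1)$ intervals of length $r$.
\end{lemma}

\begin{proof}
Let $\Delta'$ be the larger of the two distances between pasts. If the set is nonempty, Lemma~\ref{l.geom}(a) gives $|s-s'|=O(r\Delta+\langle\Delta'\rangle)$. Hence $\Delta=O(\langle\Delta'\rangle)=O_h(N\Delta')$.

Let $\xi,\xi'$ belong to the set, with $u=x(\xi')-x(\xi)$ and $|u|\ge H^{-\epsilon}r$. Put $j=\lfloor\log\frac1{|u|}\rfloor$. Both points lie in $\Gamma$. So the increments of $x_{\theta^1}$ and $x_{\theta^2}$ from $\xi$ to $\xi'$ are $u+O^*(H^{20})$ and $-u/s+O^*(H^{20})$. Apply Lemma~\ref{l.geom}(c) to $D_{zz'}(\xi')-D_{zz'}(\xi)$ and divide by $u$. We obtain
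$$
\big|\sigma_1\big(B_1+A_1(\xi^1,j)\big)+s^{-1}\sigma_2\big(B_2+A_2(\xi^2,j)\big)\big|=O(\Delta'),
$$
where $\sigma_i,B_i$ depend only on $z,z'$, and $\max|\sigma_i|\asymp\Delta'$.

For $(n-1)m\le j\le nm$, the sum $A_i(\xi^i,j)$ differs by $O(1)$ from a constant plus the corresponding sum that starts at the $n$th step of $\xi$. So (W4) shows that, for a given $\xi$, at most $b=\epsilon m(N+1)$ values of $j$ can occur.

A finite set $P\subset\R$ in which each point $y$ sees at most $b$ values of $\lfloor\log\frac1{|y'-y|}\rfloor$, $y'\in P\setminus\{y\}$, has at most $8^b$ points. To see this, cut its convex hull into eight equal parts. Each point loses one value when $P$ is replaced by its part, so induction applies. Thus every $H^{-\epsilon}r$-separated subset of the image has at most $8^b=O^*(1)$ points.
\end{proof}

\begin{lemma}\label{l.large}
Let $100\le j\le J$ and $c/\ell_j\le|R|\lessapprox1/\ell_j$, with $c>0$ fixed. Let $\Phi$ be a measurable function on $\Gamma$ with $|\Phi|\le1$. Let $Y$ be a set of states within distance $H^{-3}\ell_j$ of $z_0$, with mutual distances at least $\ell_j$, such that
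$$
\Big|\int\Phi\,e^{-iRX^z}\,d\nu\Big|\ge H^\eta\quad\text{for all }z\in Y.
$$
Then $\#Y\le H^{-\delta/2}$.
\end{lemma}

\begin{proof}
Suppose not. We first pass to a subset with comparable mutual distances. Let $n(r)$ be the largest number of points of $Y$ in a ball of radius $r\ell_j$. Then $n(r)=O(r^3)$ for $r\ge1$. So $n(H^{-\delta/12})=O(H^{-\delta/4})$, while $n(H^{-3})>H^{-\delta/2}$. It takes at most $3/\beta$ multiplications by $H^{-\beta}$ to get from the first radius to the second. Hence $n(H^{-\beta}r)/n(r)\ge c'H^{-\beta\delta/12}$ for some $r\in[H^{-\delta/12},H^{-3}]$. Since $H^{-\beta}\le r^{1/10}$, there is $Y'\subset Y$ with
$$
\#Y'\ge c'H^{-8\kappa},\qquad r\ell_j\le\dist(z,z')\le2r^{11/10}\ell_j\quad\text{for distinct }z,z'\in Y'.
$$
Let $z,z'$ be independent and uniform in $Y'$. Sum the hypothesis over $Y'$ with suitable phases, and apply the Cauchy--Schwarz inequality in $L^2(\nu)$. This gives
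\begin{equation}\label{e.cs}
H^{2\eta}\lessapprox\EE\,\Big|\int e^{iR(X^{z'}-X^z)}\,d\nu\Big|.
\end{equation}

Next we linearize. Divide the line into intervals of length $r_1=r^{-2/3}\ge H^2$. For each of the $O^*(r_1^{-\delta})$ intervals $I$ that meet $x(\Gamma)$, choose $\xi_I\in\Gamma$ with $x(\xi_I)\in I$. Let $\xi\in\Gamma$ with $x(\xi)\in I$. By Lemma~\ref{l.geom}(b), the increment of $X^{z'}-X^z$ from $\xi_I$ to $\xi$ is
$$
D_{zz'}(\xi_I)\,\big(x(\xi)-x(\xi_I)\big)+O^*\big(r_1^2\dist(z,z')\big).
$$
After multiplication by $R$, the error is $O^*(r^{-1/5})=O^*(H^{\delta/60})$. Let $\alpha_I$ be the law of $RD_{zz'}(\xi_I)$, which is supported in $[-H^{-4},H^{-4}]$. Then \eqref{e.cs} yields
\begin{equation}\label{e.lin}
H^{2\eta}\lessapprox H^{\delta/60}+\sum_I\int|\hat\nu_I|\,d\alpha_I.
\end{equation}

Put $p_I=\alpha_I[-1/r_1,1/r_1]$. If $z\ne z'$ and $|RD_{zz'}(\xi_I)|\le1/r_1$, then $|D_{zz'}(\xi_I)|\le Cr^{-1/3}\dist(z,z')$. By Lemmas~\ref{l.nondeg} and~\ref{l.slice}(b), this happens for $O^*(r^{-\delta/3}r_1^{-\delta})$ intervals $I$. Therefore
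\begin{equation}\label{e.collision}
r_1^\delta\sum_Ip_I\lessapprox\frac1{\#Y'}+r^{-\delta/3}\lessapprox H^{8\kappa}.
\end{equation}
Since $\alpha_I$ is the law of a difference of two independent, identically distributed variables, it gives mass $O(p_I)$ to every interval of length $2/r_1$.

We now use the double large sieve \cite[Lemma~2.4]{BI}. It states that for complex measures $\alpha$ on $[-P,P]$ and $\varsigma$ on $[-Q,Q]$,
$$
\Big|\iint e^{i\zeta y}\,d\alpha(\zeta)\,d\varsigma(y)\Big|^2\le C(1+PQ)\,|\alpha|^{\otimes2}\{|\zeta-\zeta'|\le\tfrac1Q\}\ |\varsigma|^{\otimes2}\{|y-y'|\le\tfrac1P\}.
$$
Take for $\varsigma$ a translate of $\nu_I^{*k}$, and for $\alpha$ the measure $\alpha_I$ times a suitable function of modulus one. Take $P=H^{-4}$ and $Q=kr_1$. With Lemma~\ref{l.slice}(c) we get
$$
\Big(\int|\hat\nu_I|\,d\alpha_I\Big)^{2k}\le\Big(\int|\hat\nu_I|^k\,d\alpha_I\Big)^2\lessapprox p_I\,r_1^{2k\delta}H^{-4\kappa}.
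$$
By H\"older's inequality and \eqref{e.collision}, the sum in \eqref{e.lin} is $O^*(H^{2\kappa/k})=O^*(H^{4\eta})$. Since $\delta/60>4\eta$, we have $H^{2\eta}\lessapprox H^{4\eta}$. This is false for small $\epsilon$.
\end{proof}

\subsection{Wave Packets}

Fix $\chi\in C_c^\infty(-1,1)$ that equals $1$ near $0$. Let $H^{-10}\le|\Xi|=O_h(H^{-10})$ and $\psi(u)=\chi(u)e^{i\Xi u}$. For $0\le j\le J$, put
$$
F_j(z,t)=H^{-j}\,\EE_z\,\psi\big(H^{-j}v(t-X^z)\big).
$$
This vanishes unless $t=O(1)$. By Lemma~\ref{l.slice}(a),
\begin{equation}\label{e.trivial}
|F_j|\lessapprox1,\qquad\big|\partial_t^2\big(e^{-i\Xi H^{-j}vt}F_j\big)\big|\lessapprox H^{-2j}.
\end{equation}
Write $t_w=(t-X_w)/r_w$. The Markov property and \eqref{e.renorm} give
\begin{equation}\label{e.recursion}
F_j(z,t)=H^{-n}\sum_wp(w|z)\,F_{j-n}(zw,t_w),
\end{equation}
where $w$ runs over the paths of $nN$ steps from $z$. Only paths with $X_w=t+O(H^n)$ contribute.

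\begin{lemma}\label{l.cont}
Suppose that $\dist(z,z')\le H^{j+25}$ and $|v-v'|\le H^{25}$. Then
$$
|F_j(z,t)-F_j(z',t)|\lessapprox H^{15}.
$$
Moreover, $\sum|p(w|z)-p(w|z')|\lessapprox H^{j+25}$, where the sum is over paths of $n$ steps with $X_w=t+O(H^j)$, and $jN\le n\le(j+25)N$.
\end{lemma}

\begin{proof}
Write the difference of the two products as a telescoping sum of $n$ terms. By \eqref{e.lip} and the definition of $Z^\circ$, all states that occur lie in $Z$. In each term, one factor is a difference of transition probabilities, and its sum over that step is $O^*(H^{25})$. Sum over the other steps as in Lemma~\ref{l.slice}(a). Each of the first $jN$ steps contributes $O(h^{1-\epsilon})$, and each later step contributes $1$. This proves the second claim.

For the first claim, let $w$ consist of the first $(j+25)N$ steps. By \eqref{e.lip} and $|\psi'|\lessapprox H^{-10}$, both integrands differ from $\psi(H^{-j}v(t-X_w))$ by $O^*(H^{15})$. All three functions vanish unless $X_w=t+O(H^j)$. Now use Lemma~\ref{l.slice}(a) and the second claim.
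\end{proof}

On $Z\times\R$ we use the metrics
$$
\dist_j\big((z,t),(z',t')\big)=\max\Big\{\frac{\dist(z,z')}{\ell_j},\ \frac{|t-t'|}{\ell_j},\ \frac{|v-v'|}{H^{30}}\Big\}.
$$
A superscript $0$ marks quantities computed at $(z_0,t_0)$. Let $M_j(z_0,t_0)$ be the supremum of $|F_{j-20}|$ over the points
\begin{equation}\label{e.seen}
(z_0w,u),\qquad w\text{ a path of $20N$ steps from }z_0,\quad|u-t_w^0|\le H^{-4}\ell_{j-20}.
\end{equation}

\begin{lemma}\label{l.ahead}
Let $100\le j\le J$, $M=M_j(z_0,t_0)$, and $R=\Xi H^{-j}v_0$. There is a function $\Phi$ on $\Gamma$ with $|\Phi|\le1$ such that, whenever $\dist_j((z,t),(z_0,t_0))\le H^{-3}$,
$$
|F_j(z,t)|\le M\,\Big|\int\Phi\,e^{-iRX^z}\,d\nu\Big|+O^*(HM+H^{13}).
$$
\end{lemma}

\begin{proof}
Put $l=j-20$. By \eqref{e.recursion}, \eqref{e.lip}, and Lemma~\ref{l.cont},
\begin{equation}\label{e.frozen}
F_j(z,t)=H^{-20}\sum_wp(w|z_0)\,F_l(z_0w,t_w)+O^*(H^{15}),
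\end{equation}
where the sum is over paths with $X_w^0=t_0+O(H^{20})$. For $\xi=w\xi'$ we have $t_w=(t-X^z(\xi))/r_w+X^{zw}(\xi')$. So by \eqref{e.lip}, the difference $u_w=t_w-t_w^0$ satisfies
\begin{equation}\label{e.phase}
r_w^0u_w=t-t_0-X^z(\xi)+X^{z_0}(\xi)+O^*(H^{j+27})\quad\text{for all }\xi\in[w].
\end{equation}
In particular $|u_w|\lessapprox H^{l+7}$.

The function $G(u)=e^{-iRr_w^0u}F_l(z_0w,t_w^0+u)$ is bounded by $M$ for $|u|\le H^{l+6}$. By \eqref{e.trivial}, $|G''|\lessapprox H^{-2l}$. Hence $|G'|\lessapprox MH^{-l-6}+H^{6-l}$ on that interval, and therefore
$$
F_l(z_0w,t_w)=e^{iRr_w^0u_w}F_l(z_0w,t_w^0)+O^*(HM+H^{13}).
$$
Insert this and \eqref{e.phase} into \eqref{e.frozen}. The error in the phase is $O^*(H^{17})$. The lemma follows with $M\Phi(\xi)=F_l(z_0w,t_w^0)\,e^{iRX^{z_0}(\xi)}$ for paths $\xi$ that begin with $w$. This function vanishes outside $\Gamma$ if $C_1$ is large.
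\end{proof}

\begin{lemma}\label{l.decay}
For large $N$, we have $\sup|F_J|\le H^{11}$.
\end{lemma}

\begin{proof}
Divide $Z\times\R$ into \emph{cells of level $j$} by a grid of mesh $\ell_j$ in $\theta^1,\theta^2,s,t$ and mesh $H^{30}$ in $v$. Here we view pasts as points on the stable sides of the rectangles. A $\dist_j$-ball of radius $r\ge1$ meets $O(r^5)$ cells. For a cell $Q$ of level $j$, put $a(Q)=\sup_Q|F_j|$. Call $Q$ \emph{large} if $a(Q)\ge H^{12-j/J}$, and put
$$
\mathcal N_j=\sum_{Q\text{ large, of level }j}a(Q)^q.
$$
By \eqref{e.trivial}, $\mathcal N_j\le H^{-500}$ for $j\le100$. We claim that for $100<j\le J$,
\begin{equation}\label{e.key}
\mathcal N_j\lessapprox H^{\delta/2}\mathcal N_{j-1}+H^{20}\mathcal N_{j-20}.
\end{equation}
Given this, induction yields $\mathcal N_j\le H^{\delta(j-100)/3-500}$. By \eqref{e.J}, no cell of level $J$ is large, which is the assertion of the lemma.

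To prove \eqref{e.key}, let $M(Q)$ be the supremum of $M_j(z_0,t_0)$ over the points within $\dist_j$-distance $H^{-3}$ of $Q$. Call a large cell \emph{coherent} if $a(Q)>H^{\eta/2}M(Q)$. We will use the following remark. Let $w$ be a path of $nN$ steps with $n\le20$, and suppose that the cell of level $j-n$ containing $(zw,t)$ is known. The two words formed by $w$ are suffixes of the pasts of $zw$, with contraction $\asymp H^n$. So there are $O(1)$ possibilities for these words. There are $C^N=O^*(1)$ ways to cut them into steps.

\emph{Large cells that are not coherent.} For such a cell $Q$, there is a large cell $Q'$ of level $j-20$ with $a(Q)\le2H^{\eta/2}a(Q')$. It contains a point \eqref{e.seen} for some $(z_0,t_0)$ within distance $H^{-3}$ of $Q$. Given $Q'$, the remark together with \eqref{e.contract} and \eqref{e.lip} confines $(z_0,t_0)$ to $O(1)$ balls of $\dist_j$-radius $O^*(H^{-44})$. So each $Q'$ arises from at most $H^{-230}$ cells $Q$. These cells therefore contribute at most
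$$
2^qH^{q\eta/2-230}\mathcal N_{j-20}\lessapprox H^{20}\mathcal N_{j-20}.
$$

\emph{Coherent cells.} In each coherent cell $Q$, mark a point $(z,t)$ with $|F_j(z,t)|\ge a(Q)/2$, and apply \eqref{e.recursion} there with $n=1$. There are $O^*(H^{-\delta})$ terms, each with weight $O^*(H^\delta)$. Let $Q_w$ be the cell of level $j-1$ that contains $(zw,t_w)$. The terms in which $Q_w$ is not large add up to $O^*(H^{1/J}a(Q))$, which is at most $a(Q)/4$. By H\"older's inequality,
\begin{equation}\label{e.onestep}
a(Q)^q\lessapprox H^\delta\sum_{w:\ Q_w\text{ large}}a(Q_w)^q.
\end{equation}
It remains to show that a given large cell $Q'$ equals $Q_w$ for only $O^*(H^{-\delta/2})$ pairs $(Q,w)$ with $Q$ coherent.

By the remark we may fix $w$. By \eqref{e.contract}, \eqref{e.lip}, and $t=X_w+r_wt_w$, any two marked points that $w$ sends into $Q'$ satisfy
\begin{equation}\label{e.plank}
\dist(z,z')\lessapprox H^{-2}\ell_j,\qquad|t-t'|\lessapprox\dist(z,z')+\ell_j,\qquad|v-v'|\lessapprox H^{30}.
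\end{equation}
Take one of these points as $(z_0,t_0)$. Then Lemma~\ref{l.ahead} applies to all of them, with the same $R$ and $\Phi$. For each of their cells, $M\le M(Q)<H^{-\eta/2}a(Q)$ and $a(Q)\ge H^{12}$. So the error term in that lemma is at most $a(Q)/4$, and
$$
\Big|\int\Phi\,e^{-iRX^z}\,d\nu\Big|\ge\tfrac14H^{\eta/2}\ge H^\eta.
$$
By Lemma~\ref{l.large}, the states of these marked points are covered by at most $H^{-\delta/2}$ balls of radius $\ell_j$. By \eqref{e.plank}, each ball accounts for $O^*(1)$ cells. Summing \eqref{e.onestep} over the coherent cells gives the first term of \eqref{e.key}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.density}]
Let $\varphi$ be a Schwartz function that generates a Littlewood--Paley decomposition, with $\hat\varphi$ supported in $\{\frac12\le|\zeta|\le2\}$. Given a large $R$, let $N$ be maximal with $H^{-J-10}\le R/2$. Then $\Xi_0=RH^J$ satisfies $2H^{-10}\le\Xi_0=O_h(H^{-10})$. Integrate $F_J$ against $\hat\varphi(\Xi/\Xi_0)\,d\Xi$. With $U=v(t-X^z)$, Lemma~\ref{l.decay} gives
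$$
\EE_z\big[\chi(H^{-J}U)\,R\varphi(RU)\big]=O(\Xi_0H^{11})=O_h(H).
$$
Since $\varphi$ decays rapidly, removing the factor $\chi$ costs $O(H)$. So the Littlewood--Paley piece at frequency $R$ of the law of $vX^z$ is $O_h(R^{-1/(J+10)})$ in the supremum norm. Hence $X^z$ has a density that is H\"older continuous, uniformly in $z$. The law of $X^z$ depends weakly continuously on $z$, and joint continuity follows from the Arzel\`a--Ascoli theorem.
\end{proof}

\section{Intervals in the Spectrum}\label{s.intervals}

The following argument is the recurrent compact set criterion of \cite{MY}, applied to a superlevel set of $g$.

\begin{proof}[Proof of Theorem~\ref{t.horseshoe}]
For paths of $n$ steps we have
$$
g(z,t)=\sum_wp(w|z)\,|r_w|^{-1}g(zw,t_w).
$$
Only paths with $X_w=t+O(h^n)$ contribute. Their weights $p(w|z)|r_w|^{-1}$ add up to at most
$$
Ch^{-n}\,\PP_z(|X^z-t|\le Ch^n)\le C'\big(g(z,t)+o(1)\big)
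$$
as $n\to\infty$, uniformly in $(z,t)$. Choose $0<c_1\le1/(4C')$ so small that $\max_tg(z,t)\ge2c_1$ for every $z$. We can then fix a large $n$ with the following property:
\begin{equation}\label{e.recurrent}
\text{if }g(z,t)\ge c_1,\text{ then }g(zw,t_w)\ge2c_1\text{ for some path $w$ of $n$ steps}.
\end{equation}

Let $\mathcal D$ be the set of maps $\phi:[0,1]\to\R$ with $\phi(0)=0$, $\phi'(0)=1$, and $\gamma$-H\"older seminorm of $\phi'$ at most $\varepsilon_1$. We claim that for small $\varepsilon_1$,
\begin{equation}\label{e.stable}
t\in\phi_1(K_{\theta^1})+s\,\phi_2(K_{\theta^2})\quad\text{whenever }g(z,t)\ge c_1\text{ and }\phi_1,\phi_2\in\mathcal D.
\end{equation}
Take $w=(a^1,a^2)$ from \eqref{e.recurrent}, and write $b_i=c(\theta^i,a^i)$ and $r_i=r(\theta^i,a^i)$. Put
$$
\tilde\phi_i(u)=\frac{\phi_i(b_i+r_iu)-\phi_i(b_i)}{r_i\phi_i'(b_i)},\qquad\tilde s=s\,\frac{r_2\phi_2'(b_2)}{r_1\phi_1'(b_1)},\qquad\tilde t=\frac{t-\phi_1(b_1)-s\phi_2(b_2)}{r_1\phi_1'(b_1)}.
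$$
Then $\tilde\phi_i\in\mathcal D$. Let $\tilde z$ be $zw$ with its third entry replaced by $\tilde s$. The point $(\tilde z,\tilde t)$ is within $O(\varepsilon_1h^{-n})$ of $(zw,t_w)$. So $\tilde z\in Z$ and $g(\tilde z,\tilde t)\ge c_1$ if $\varepsilon_1$ is small. The distance from $t$ to the sum in \eqref{e.stable} is at most $|r_1\phi_1'(b_1)|\le\frac12$ times the corresponding distance for the new data. These distances are uniformly bounded, so they all vanish. This proves \eqref{e.stable}. In particular, every sum in \eqref{e.stable} contains an interval.

By transversality and the regularity of the stable foliation, $\mathcal K_i$ is a countable union of sets $\phi(K_\theta)$, where $\phi$ is a $C^{1+\gamma}$ embedding. So $\dim_H\mathcal K_i=d_i$. Given $E_i\in\mathcal K_i$, choose small cylinders of such sets around $E_1$ and $E_2$, with a ratio of lengths in $[r_0,1/r_0]$, and rescale as above. Their sum is an affine image of a sum as in \eqref{e.stable}. Hence $\mathcal K_1+\mathcal K_2$ contains intervals arbitrarily close to $E_1+E_2$.
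\end{proof}

We now return to the trace map, with no assumption on $\delta$. For the horseshoes $\Lambda_{\lambda_1}$ and $\Lambda_{\lambda_2}$, let $V_\varepsilon(z)$ be the Lebesgue measure of the closed $\varepsilon$-neighborhood of $K_{\theta^1}+sK_{\theta^2}$. For $\varepsilon>0$ this is continuous in $z$. By compactness,
$$
\Theta(\lambda_1,\lambda_2):=\max_ZV_0=\inf_{\varepsilon>0}\max_ZV_\varepsilon.
$$
Locally in the couplings we may use the same coding and the same $r_0$, and then $x_\theta(\xi)$ is jointly continuous in $(\lambda,\theta,\xi)$. So $\Theta$ is upper semicontinuous.

\begin{lemma}\label{l.thin}
{\rm (a)} If $d(\lambda_1)+d(\lambda_2)=1$, then $\Theta(\lambda_1,\lambda_2)=0$.

{\rm (b)} With a constant $C$ that is locally uniform in $(\lambda_1,\lambda_2)$,
$$
\limsup_{r\to0}\ \sup_{E_i\in\Sigma_{\lambda_i}}\frac1r\Leb\big((\Sigma_{\lambda_1}\cap B(E_1,r))+(\Sigma_{\lambda_2}\cap B(E_2,r))\big)\le C\,\Theta(\lambda_1,\lambda_2).
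$$
\end{lemma}

\begin{proof}
(a) The set $K_{\theta^1}\times K_{\theta^2}$ has finite length and two projections of measure zero. By Besicovitch's projection theorem \cite[Chapter~6]{Fa}, $V_0=0$ for almost every $s$. By \eqref{e.renorm}, for every $z$,
$$
V_0(z)\le Ch\sum_{w\in\mathcal S_h(z)}V_\varepsilon(zw).
$$
Lemma~\ref{l.renewal} with $\delta=0$ gives $V_0(z)\le C\int V_\varepsilon\,d\mathfrak m$. The right-hand side tends to zero with $\varepsilon$.

(b) The spectrum $\Sigma_\lambda$ is a finite disjoint union of sets $\phi(K_\theta)$. This is the form in which transversality shows that it is dynamically defined \cite{DG09,DGY}. Write $E_i=\phi_i(y_i)$ with $y_i=x_{\theta^i}(\xi^i)$. Let $a^i$ be the shortest prefix of $\xi^i$ for which $u_i=\phi_i'(y_i)\,r(\theta^i,a^i)$ satisfies $|u_i|\le Cr$. If $C$ is large and $r$ is small, the image of the cylinder $[a^i]$ contains $\Sigma_{\lambda_i}\cap B(E_i,r)$. This image lies within $o(r)$ of a translate of $u_iK_{\theta^ia^i}$. Since $r_0\le|u_2/u_1|\le1/r_0$, the claim follows.
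\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Part (a) follows from Theorems~\ref{t.horseshoe} and~\ref{t.twist}. For (b), cover $\Sigma_{\lambda_1}\times\Sigma_{\lambda_2}$ by $O(r^{-d(\lambda_1)-d(\lambda_2)})$ squares of side $r$. Each square contributes measure $O(r)$ to the sum. If the dimensions add up to one, it contributes $o(r)$ by Lemma~\ref{l.thin}. So the sum has measure zero. It is compact and has no isolated points, and hence it is a Cantor set.
\end{proof}

\section{Cantorvals}

Let $N_\lambda$ be the integrated density of states of $H_{\lambda,\omega}$. By \cite{DGY}, the bounded gaps of $\Sigma_\lambda$ are indexed by $m\in\Z\setminus\{0\}$, with $N_\lambda=\{m\alpha\}$ on the $m$th gap. Let $e_m(\lambda)$ be the left endpoint of this gap, and let $e_0(\lambda)=\max\Sigma_\lambda$. These are the points of $\Sigma_\lambda$ that are isolated from the right.

Each $e_m(\lambda)$ corresponds to an intersection of the line of initial conditions with the stable manifold of a periodic point, and it is continued in $\lambda$ together with that intersection \cite{DG11,DGY}. By transversality, $e_m$ is real analytic on $(0,\infty)$.

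\begin{lemma}\label{l.endpoints}
If $e_m+e_n=e_{m'}+e_{n'}$ identically in $\lambda$, then $\{m,n\}=\{m',n'\}$. The same holds for the points isolated from the left.
\end{lemma}

\begin{proof}
Clearly $e_0\to2$ as $\lambda\to0$. We claim that for $m\ne0$,
\begin{equation}\label{e.expansion}
e_m(\lambda)=-2\cos(\pi\{m\alpha\})+\lambda(\alpha-c_m)+o(\lambda),\qquad c_m=\frac{|\sin\pi m\alpha|}{\pi|m|},
\end{equation}
and that the right endpoint has the same expansion with $\alpha+c_m$.

Let $k=\pi(1-\{m\alpha\})$, $E=2\cos k+\lambda e$, and $V_n=\chi_{[1-\alpha,1)}(n\alpha\bmod1)$. The Pr\"ufer angle \cite{KLS} of a solution at energy $E$ satisfies
$$
\vartheta_{n+1}=\vartheta_n+k+\frac{\lambda(V_n-e)}{\sin k}\sin^2(\vartheta_n+k)+O(\lambda^2),
$$
and $\vartheta_n/n\to\pi(1-N_\lambda(E))$. Put $\phi_n=\vartheta_n-nk$. We have $2k\equiv-2\pi m\alpha$ modulo $2\pi$, and $c_m$ is the modulus of the $m$th Fourier coefficient of $\chi_{[1-\alpha,1)}$. So equidistribution of $n\alpha$ gives, uniformly in $n$,
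$$
\phi_{n+L}-\phi_n=\frac{\lambda L}{2\sin k}\Big(\alpha-e-c_m\cos(2\phi_n+\phi_*)+o_{L\to\infty}(1)+O(\lambda L)\Big)
$$
with a constant $\phi_*$. Take $L$ large and then $\lambda$ small. If $|e-\alpha|<c_m$, the drift takes both signs, so $\phi_n$ is bounded and $N_\lambda(E)=\{m\alpha\}$. If $|e-\alpha|>c_m$, then $\phi_n$ grows linearly and $N_\lambda(E)\ne\{m\alpha\}$. The level set of $N_\lambda$ is the closed gap, so \eqref{e.expansion} follows.

By the Gelfond--Schneider theorem, $e^{i\pi\alpha}$ is transcendental. Hence the numbers $\cos\pi m\alpha$, $m\ge0$, are linearly independent over $\mathbb Q$, and the numbers $c_m$, $m\ge1$, are distinct. The limits of $e_m$ and $e_{-m}$ at $\lambda=0$ are the two numbers $\pm2\cos\pi m\alpha$. So the limit of $e_m+e_n$ determines $\{m,n\}$, unless it is zero. In that case $n=-m\neq0$, and the first-order term $2\lambda(\alpha-c_m)$ determines $|m|$. The argument for the other endpoints is the same.
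\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cantorval}]
For $\lambda<\lambda_*$ we have $d(\lambda)>\frac12$, so $S=\Sigma_\lambda+\Sigma_\lambda$ is the closure of its interior. By Lemma~\ref{l.thin}(a) and upper semicontinuity, there is $\lambda'<\lambda_*$ such that the bound in Lemma~\ref{l.thin}(b) is less than $\frac12$ for $\lambda_1=\lambda_2=\lambda\in(\lambda',\lambda_*)$.

Fix such a $\lambda$, and let $E\in S$ be isolated from the right. In every representation $E=E_1+E_2$ with $E_i\in\Sigma_\lambda$, both $E_i$ are isolated from the right. Suppose that the representation is unique up to order. By compactness, for small $r$,
$$
S\cap(E-r,E]\subset\big(\Sigma_\lambda\cap(E_1-r,E_1]\big)+\big(\Sigma_\lambda\cap(E_2-r,E_2]\big).
$$
This set has measure less than $r/2$. So gaps of $S$ accumulate at $E$ from the left. The argument always applies to $E=\max S$, and hence $S$ has infinitely many gaps.

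By Lemma~\ref{l.endpoints} and analyticity, for $\lambda$ outside a countable set the representation is unique up to order for every point of $S$ that is isolated from one side. Then every endpoint of every gap, bounded or not, is accumulated by other gaps. So no component of $S$ is isolated. The space of components is then compact, metrizable, and perfect, and therefore uncountable.
\end{proof}

\section{Extensions and Generalizations}

We close with some directions that are not settled here.

\begin{itemize}
\item {\bf The Full Phase Diagram.} Problem~8.7 of \cite{DEG} asks for more than Theorems~\ref{t.main} and~\ref{t.cantorval} provide. It predicts that the three regimes (finitely many intervals, Cantorval, Cantor set) occupy three consecutive intervals of couplings. We have not located the coupling at which infinitely many gaps first appear. We also do not know whether the countable exceptional set in Theorem~\ref{t.cantorval} is empty.

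\item {\bf Other Substitutions.} Theorem~\ref{t.horseshoe} uses the model only through hyperbolicity, transversality, and the twist. For another substitution whose trace map has the first two properties, the analog of Theorem~\ref{t.main}(a) reduces to a computation at two periodic orbits.

\item {\bf The Cubic Fibonacci Hamiltonian.} We expect $\Sigma_\lambda+\Sigma_\lambda+\Sigma_\lambda$ to contain intervals exactly when $d(\lambda)>\frac13$. The slices then lie in planes, and our method would need a version of (W3) that keeps them from concentrating near lines.
\end{itemize}

\end{document}
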